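\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\nR}{\mathbb{R}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cLR}{\mathcal{LR}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\langle}
\newcommand{\sd}{\rangle}
\newcommand{\quand}{\quad\text{and}\quad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ini}{in}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
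\newtheorem{Exa}[Th]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\begin{document}

\title[Log-concavity of Kazhdan--Lusztig cells]{Log-concavity of Kazhdan--Lusztig cells and supermodularity of Lusztig's $\mathbf{a}$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Kazhdan--Lusztig left cell of a Coxeter group of finite rank determines a homogeneous polynomial. For a finite Weyl group it is Joseph's Goldie rank polynomial. For the lowest two-sided ideal of an affine Hecke algebra it gives the dimensions of simple modules in large characteristic. We prove that this polynomial is always Lorentzian, and we determine exactly which monomials occur in it. We deduce that Lusztig's $\mathbf{a}$-function is supermodular with respect to parabolic subgroups, and that it satisfies a min--max formula on products of elements with disjoint supports.
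\end{abstract}

\maketitle

\section{Introduction}

The two-sided cells of a Coxeter group $W$ give a filtration of its Hecke algebra by ideals. When $W$ is an affine Weyl group, the lowest of these ideals is well understood. By work of Xi \cite{Xi} and Guilhot \cite{Gui}, it is generated by the Kazhdan--Lusztig element $C_{w_0}$ of the finite Weyl group, and its one-sided cells are reached from $C_{w_0}$ by means of explicit elements $\mathbf{P}(z)$. These elements have a concrete meaning when they act on polynomials. The element $C_{w_0}$ produces Weyl's dimension polynomial, and $\mathbf{P}(z)$ turns it into the polynomial which gives the dimensions of a family of simple modules of an algebraic group. For a finite Weyl group there is a similar polynomial for every left cell, the Goldie rank polynomial of Joseph \cite{Jos}.\\

All these polynomials are alternating sums weighted by values of Kazhdan--Lusztig polynomials, and little can be read off from the definition. For finite Weyl groups they are nonnegative combinations of the volume polynomials of components of Springer fibres; see \cite{BBM}. Volume polynomials of irreducible varieties have a strong concavity property: they are \emph{Lorentzian} in the sense of Br\"and\'en and Huh \cite{BH}. This has been used for Schur polynomials and related characters in \cite{HMMS}. However, the property is not preserved by sums, several components may occur even in type $A$ \cite{Wred}, and a general Coxeter group has no flag variety.\\

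In this paper $(W,S)$ is any Coxeter system of finite rank, with equal parameters. For $I\subset S$ we write $w=w^Iw_I$, where $w_I\in W_I$ and $w^I$ has minimal length in $wW_I$. Joseph's formula makes sense in this generality. It yields a polynomial $p_w$ in variables indexed by $S$, homogeneous of degree $\ba(w)$, which only depends on the left cell of $w$. We prove three results.
\begin{enumerate}
\item The polynomial $p_w$ is Lorentzian; see Section \ref{main1}.
\item A monomial $\prod x_s^{m_s}$ of degree $\ba(w)$ occurs in $p_w$ if and only if $\sum_{s\in I}m_s\geq \ba(w_I)$ for all $I\subset S$. Moreover
$$\ba(w_I)+\ba(w_J)\leq \ba(w_{I\cup J})+\ba(w_{I\cap J})\quad\text{for all } I,J\subset S;$$
see Section \ref{newton}.
\item If $x$ and $y$ have disjoint supports, then $\ba(xy)$ is the maximum of $\ba(x_K)+\ba((y^{-1})_L)$ over all pairs of commuting subsets $K$, $L$ of these supports; see Section \ref{minmax}.
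\end{enumerate}
Thus each left cell carries a generalised permutohedron, described by the $\ba$-function. In Section \ref{weyl} we apply this to finite and affine Weyl groups. We find that Goldie ranks of primitive ideals, and dimensions of restricted simple modules in large characteristic, are log-concave in translation families.\\

The proof of (1) rests on the relative Hodge--Riemann relations for Soergel bimodules, due to Elias and Williamson \cite{EWrel}. For (2) we adjoin generators to $W$ one at a time. Each new generator differentiates $p_w$, while its effect on the $\ba$-function can be computed in the Hecke algebra.\\

We do not settle the two main general conjectures on cells. Our methods say nothing about Lusztig's conjectures P1--P15 for arbitrary unequal parameters. His conjecture that every two-sided cell meets a finite parabolic subgroup \cite[13.12]{bible} is only translated into a statement about the $p_w$, in Corollary \ref{meets}.

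\section{Coxeter groups and polynomials}

\subsection{Geometric realisation}
Let $m_{st}$ be the order of $st$ and set $A_{st}=-2\cos(\pi/m_{st})$. We fix a real vector space $\fh$ with linearly independent families $(\al_s^\vee)_{s\in S}$ in $\fh$ and $(\al_s)_{s\in S}$ in $\fh^*$ such that $\sg \al_s,\al_t^\vee\sd=A_{st}$, of minimal dimension with this property. The group $W$ acts on $\fh^*$ by $s\la=\la-\sg\la,\al_s^\vee\sd\al_s$, and hence on the symmetric algebra $R$ of $\fh^*$. We write $R_k$ for the space of homogeneous polynomials of degree $k$.

\medskip

The \emph{coordinates} of $\la\in\fh^*$ and of $\mu\in\fh$ are
$$\la_s=\sg\la,\al_s^\vee\sd\quand \mu_s=\sg\al_s,\mu\sd\qquad(s\in S).$$
Both coordinate maps have image $\nR^S$. A vector is \emph{dominant regular} if all its coordinates are positive. For $f\in\nR[x_s\mid s\in S]$ we write $f(\la)$ and $f(\mu)$ for the values of $f$ at these coordinates, and $f(\al)\in R$ for the result of substituting $\al_s$ for $x_s$.

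\begin{Lem}\label{by}
For each $y\in W$ there is a unique bilinear form $b_y$ on $\nR^S$ such that
$$\sg\la-y\la,\mu\sd=b_y(\mu,\la)\quad\text{for all }\la\in\fh^*,\ \mu\in\fh.$$
We have $b_{y^{-1}}(\xi,\eta)=b_y(\eta,\xi)$. If $y\in W_I$, then $b_y$ only involves the coordinates in $I$, and it is the same whether computed in $W_I$ or in $W$.
\end{Lem}
\begin{proof}
Write $y=s_1\cdots s_k$ and expand the product of the operators $1-\al_{s_i}\otimes\al_{s_i}^\vee$. This gives
$$b_y(\xi,\eta)=\sum_{r\geq1}\ \sum_{i_1<\dots<i_r}(-1)^{r-1}\,\xi_{s_{i_1}}A_{s_{i_1}s_{i_2}}\cdots A_{s_{i_{r-1}}s_{i_r}}\eta_{s_{i_r}}.$$
All the statements follow, since $A$ is symmetric.
\end{proof}

\subsection{Lorentzian polynomials}
Let $f\in\nR[x_s\mid s\in S]$ be homogeneous of degree $a$, and let $\supp f\subset\nN^S$ be the set of exponents of its monomials. For $m\in\nZ^S$ and $I\subset S$ we set $m(I)=\sum_{s\in I}m_s$. We denote by $(e_s)$ the standard basis of $\nR^S$ and by $D_\xi$ the derivative in the direction $\xi\in\nR^S$.

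\begin{Def}[\cite{BH}]
The polynomial $f$ is \emph{Lorentzian} if
\begin{enumerate}
\item its coefficients are nonnegative;
\item for $m,m'\in\supp f$ and $s$ with $m_s>m'_s$, there is $t$ with $m_t<m'_t$ and $m-e_s+e_t\in\supp f$;
\item every partial derivative of $f$ of order $a-2$ is a quadratic form with at most one positive eigenvalue.
\end{enumerate}
\end{Def}

We will use the following facts. The first three are in \cite[Section 2]{BH}; see in particular Theorems 2.10, 2.25, 2.30 and Proposition 2.33 there. The last one is the description of the sets satisfying (2) in \cite[Section 4.4]{Mur}.
\begin{itemize}
\item[(L1)] Lorentzian polynomials are stable under limits, under positive rescalings of the variables and under the $D_\xi$ with $\xi\in\nR_{\geq0}^S$.
\item[(L2)] A homogeneous $f$ with nonnegative coefficients is Lorentzian if and only if every $D_{\xi_1}\cdots D_{\xi_k}f$, with $k\geq 0$ and $\xi_i\in\nR^S_{\geq0}$, is zero or log-concave on $\nR^S_{>0}$.
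\item[(L3)] Let $f\neq0$ have nonnegative coefficients and degree $a\geq2$. Then $f$ is log-concave on $\nR_{>0}^S$ if and only if $f^{1/a}$ is concave there, if and only if the Hessian of $f$ has exactly one positive eigenvalue at each point of $\nR^S_{>0}$.
\item[(L4)] Let $f\neq0$ be Lorentzian and let $o(I)=\min\{m(I)\mid m\in\supp f\}$. Then $o(I)+o(J)\leq o(I\cup J)+o(I\cap J)$, and $\supp f$ consists of all $m\in\nZ^S$ such that $m(S)=a$ and $m(I)\geq o(I)$ for all $I$.
\end{itemize}

\begin{Lem}\label{criterion}
Assume that for all $\xi_1,\ldots,\xi_a\in\nR_{>0}^S$ we have $D_{\xi_1}\cdots D_{\xi_a}f>0$ and, if $a\geq 2$, that the quadratic form $D_{\xi_1}\cdots D_{\xi_{a-2}}f$ has exactly one positive eigenvalue. Then $f$ is Lorentzian.
\end{Lem}
\begin{proof}
Letting the $\xi_i$ tend to basis vectors shows that the coefficients are nonnegative. Let $g=D_{\xi_1}\cdots D_{\xi_k}f$ with $\xi_i\in\nR^S_{>0}$. If $k\leq a-2$, the Hessian of $g$ at $\xi\in\nR^S_{>0}$ is a positive multiple of the Hessian of $D_\xi^{a-k-2}g$, so $g$ is log-concave by (L3). If $k=a-1$ or $k=a$ this is clear. Passing to the limit in the $\xi_i$, we obtain the condition in (L2).
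\end{proof}

\begin{Lem}\label{split}
Let $f\neq0$ be Lorentzian and homogeneous in the variables indexed by $I$. Then $f$ is the product of a polynomial in these variables and a polynomial in the others.
\end{Lem}
\begin{proof}
Let $i$ and $j$ be the degrees of $f$ in the two sets of variables. We may assume that $i,j\geq1$. The function
$$F=D_{\xi_1}\cdots D_{\xi_i}D_{\eta_1}\cdots D_{\eta_j}f\qquad(\xi_k\in\nR^I_{>0},\ \eta_l\in\nR_{>0}^{S\setminus I})$$
is positive. Fix all its arguments except $\xi_k$ and $\eta_l$. What remains is a bilinear form, with matrix $M$ say, and it is a Lorentzian quadratic form by (L1). The number of its positive eigenvalues is the rank of $M$, so this rank is $1$. Hence all the mixed derivatives of $\log F$ with respect to some $\xi_k$ and some $\eta_l$ vanish, and $F$ is a function of the $\xi_k$ times a function of the $\eta_l$. We conclude by taking all the $\xi_k$ equal and all the $\eta_l$ equal.
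\end{proof}

\section{Kazhdan--Lusztig theory}

\subsection{Cells and the $\ba$-function}
Let $\cA=\nZ[q,q^{-1}]$. Let $\cH$ be the Hecke algebra of $W$ over $\cA$, with standard basis $(T_w)$ and quadratic relations $T_s^2=1+(q-q^{-1})T_s$. Let $\cH_{\leq0}$ be the $\nZ[q^{-1}]$-span of the $T_w$. The Kazhdan--Lusztig basis consists of the bar-invariant elements
$$C_w=\sum_{y\leq w}P_{y,w}T_y,\qquad P_{w,w}=1,\quad P_{y,w}\in q^{-1}\nZ[q^{-1}]\text{ for }y<w.$$
It is also a $\nZ[q^{-1}]$-basis of $\cH_{\leq 0}$. We have $P_{y,w}=P_{y^{-1},w^{-1}}$. If $x\in W_I$ and $y\in W_J$ with $I\cap J=\emptyset$, then $C_xC_y=C_{xy}$, because the left-hand side has the defining properties of the right-hand side.

\medskip

Write $C_xC_y=\sum_zh_{x,y,z}C_z$. The preorders $\leq_{\cL}$, $\leq_{\cR}$, $\leq_{\cLR}$ and the cells are as in \cite[Chapter 8]{bible}, so that $h_{x,y,z}\neq0$ implies $z\leq_{\cL}y$ and $z\leq_{\cR}x$. Lusztig's function is $\ba(z)=\max_{x,y}\deg h_{x,y,z}$.

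\medskip

The properties P1--P15 of \cite[14.2]{bible} hold for $W$. This follows from \cite[Chapter 15]{bible}, together with the positivity theorem of \cite{EWHodge} and the boundedness theorem of \cite{CH}. We list what we need. The last item is Geck's theorem on the induction of cells \cite{Geck}.
\begin{itemize}
\item[(A1)] We have $\ba(x)=\ba(x^{-1})$. If $x\leq_{\cLR}y$ then $\ba(x)\geq\ba(y)$. In particular $\ba(uyu')\geq\ba(y)$ when the lengths add. If $x\leq_{\cL}y$ and $\ba(x)=\ba(y)$, then $x\sim_{\cL}y$.
\item[(A2)] If $\deg h_{x,y,z}=\ba(z)$, then $z\sim_{\cL}y$.
\item[(A3)] Each left cell contains a unique element $d$ with $\deg P_{1,d}=-\ba(d)$, its Duflo involution. The leading coefficient of $P_{1,d}$ is $1$. For $w\sim_{\cL}d$, the polynomial $h_{w^{-1},w,d}$ has degree $\ba(d)$ and leading coefficient $1$.
\item[(A4)] The $\ba$-function of $W_I$ is the restriction of that of $W$. Hence $\ba(xy)=\ba(x)+\ba(y)$ if $x\in W_I$, $y\in W_J$, and $I$, $J$ are disjoint and commute elementwise.
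\item[(A5)] If $x\sim_{\cL}y$, then $x_I\sim_{\cL}y_I$ in $W_I$.
\end{itemize}
By (A1) and (A5), the function $I\mapsto\ba(w_I)$ is increasing and only depends on the left cell of $w$.

\subsection{Soergel bimodules}\label{soergel}
In the context of bimodules, $R_k$ is placed in degree $2k$. Let $\cB$ be the category of Soergel bimodules \cite{Soe}, with grading shift $(1)$ and tensor product written as juxtaposition. The notation $\Hom$ refers to morphisms of degree $0$. By \cite{Soe,EWHodge}, the split Grothendieck ring of $\cB$ is $\cH$, and the self-dual indecomposable bimodule $B_w$ has class $C_w$. We use the following results.

\medskip

(S1) We have $\Hom(B_w,B_w)=\nR$ and $\Hom(B_x,B_y(m))=0$ for $m<0$ \cite{EWHodge}.

\medskip

(S2) The category $\cB$ is pivotal \cite{EWcalc}, and the dual $B_w^\vee$ of $B_w$ is $B_{w^{-1}}$. In particular there are maps $\mathrm{coev}:R\to BB^\vee$ and $\mathrm{ev}:BB^\vee\to R$, compatible with direct sums and tensor products. For $B=B_s$ we have $BB^\vee=R\otimes_{R^s}R\otimes_{R^s}R(2)$ and
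$$\mathrm{coev}(1)=\tfrac12(\al_s\otimes1\otimes1+1\otimes1\otimes\al_s),\qquad \mathrm{ev}(f\otimes g\otimes h)=f\,\frac{g-sg}{\al_s}\,h.$$

\medskip

(S3) Let $B_z^!$ be the largest sub-bimodule, and $B_z^*$ the largest quotient, of $B_z$ on which the two actions of $R$ agree. They are free graded $R$-modules. The coefficient of $q^{-i}$ in $P_{1,z}$ is the number of generators of $B_z^!$ in degree $i$, and also that of $B_z^*$ in degree $-i$. Specialise $R\to\nR[t]$ by restriction to the line through a dominant regular element of $\fh$. The local hard Lefschetz theorem \cite[Theorem 1.1]{Wloc} states that $\nR[t]\otimes_RB_z^!\to\nR[t]\otimes_RB_z^*$ is injective, and that its cokernel $Q$ satisfies
$$t^i:Q^{-i-1}\overset{\sim}{\longrightarrow}Q^{i-1}\quad\text{for all }i\geq0.$$

\medskip

(S4) For $B\in\cB$ let $H^i_z(B)$ be the multiplicity space of $B_z(-i)$ in $B$, defined by the perverse filtration \cite[Section 2.2]{EWrel}. A morphism of degree $m$ induces maps $H_z^i\to H_z^{i+m}$, functorially. Let $H=\bigoplus_iH_z^i(B_xB_y)$. Its graded dimension is $h_{x,y,z}$, it lives in degrees of one parity, and it carries a nondegenerate graded symmetric form $(\ ,\ )$. Multiplication by $\la\in\fh^*$ between the two tensor factors induces commuting self-adjoint operators of degree $2$ on $H$.

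The relative Hodge--Riemann relations \cite[Theorem 1.2 and Section 3.1]{EWrel} state the following. There are signs $\varepsilon_k$ with $\varepsilon_{k-2}=-\varepsilon_k$ such that, for every dominant regular $\la$ and every $k\geq0$, the map $\la^k:H^{-k}\to H^k$ is bijective and $\varepsilon_k(u,\la^ku)>0$ for all nonzero $u\in H^{-k}$ with $\la^{k+1}u=0$.

\medskip

(S5) Cattani \cite{Cat} proved that when these relations hold on an open convex cone of commuting operators, they also hold in mixed form. Thus, for dominant regular $\la_1,\ldots,\la_{k+1}$, we have
$$\varepsilon_k(u,\la_1\cdots\la_ku)>0\quad\text{for all nonzero $u\in H^{-k}$ with }\la_1\cdots\la_{k+1}u=0.$$

\section{On the polynomial of a left cell}\label{main1}

\subsection{The operators $c_w$}
For $w\in W$ we define an operator on $R$ by
$$c_w=\sum_{y\leq w}(-1)^{\ell(y)}P_{y,w}(1)\,y.$$
It is the image of $C_w$ under the ring homomorphism $\cH\to\End_\nR(R)$ given by $q\mapsto1$ and $T_s\mapsto-s$. We first rewrite this alternating sum as a categorical trace. For $B\in\cB$ and $f\in R$, let $\tr_B(f)\in R$ be the image of $1$ under
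$$R\xrightarrow{\ \mathrm{coev}\ }BB^\vee\xrightarrow{\ f\ }BB^\vee\xrightarrow{\ \mathrm{ev}\ }R,$$
where $f$ acts between the two factors.

\begin{Lem}\label{trace}
We have $\tr_{B_w}=c_w$.
\end{Lem}
\begin{proof}
By (S2), the operator $\tr_B$ only depends on the isomorphism class of $B$. It is additive in $B$, it is unchanged by shifts, and $\tr_{BB'}=\tr_B\circ\tr_{B'}$. So it defines a ring homomorphism $\cH\to\End_\nR(R)$ which sends $q$ to $1$. The formulas in (S2) give $\tr_{B_s}=1-s=c_s$.
\end{proof}

Let $d$ be a Duflo involution and $a=\ba(d)$. By (A3) and (S3) there are nonzero maps
$$\iota_d:R\to B_d(a)\quand \epsilon_d:B_d(-a)\to R,$$
unique up to scalars. Up to shift they can be composed, and the composite is multiplication by an element $f_d\in R_a$. These maps, and their interplay with the relative hard Lefschetz theorem, are familiar from the rigidity theorem for cells in \cite{EWrel} and from \cite{EH}.

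\begin{Lem}\label{fd}
We have $f_d\neq0$.
\end{Lem}
\begin{proof}
We may assume that $d\neq1$. Let $M=\nR[t]\otimes_RB_d^*$ and let $Q$ be as in (S3). A homogeneous basis of $B_d^*$ has one element $m_0$ of degree $-a$, and all its other elements have smaller degree. The map $\epsilon_d$ factors through $B_d^*$. For degree reasons it kills the other basis elements, so it sends $m_0$ to a nonzero constant.

The element $\iota_d(1)$ belongs to a basis of $B_d^!$, so its image in $M^a$ is nonzero. Write this image as $c\,t^am_0+t^{a+1}m$ with $c\in\nR$ and $m\in M^{-a-2}$. If $f_d=0$ then $c=0$. In that case $m$ is a nonzero element of $M^{-a-2}=Q^{-a-2}$ which is killed by $t^{a+1}$ in $Q$. This contradicts (S3).
\end{proof}

\begin{Prop}\label{rankone}
Let $w\in W$, let $a=\ba(w)$ and let $d$ be the Duflo involution in the left cell of $w^{-1}$. Let $H=\bigoplus_iH^i_d(B_wB_{w^{-1}})$. Then $H^i=0$ for $|i|>a$, and $H^{-a}$ is spanned by a single nonzero vector $e$. We have $c_wR_k=0$ for $k<a$, and there is $\kappa\in\nR^\times$ such that
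$$c_wf=\kappa\,(e,fe)\,f_d\quad\text{for all }f\in R_a.$$
\end{Prop}
\begin{proof}
The statement about $H$ follows from (A3). Let $B=B_wB_{w^{-1}}$. Choose a split injection $j:B_d(a)\to B$ and a split surjection $\pi:B\to B_d(-a)$. By adjunction and (S1), the spaces $\Hom(R,B)$ and $\Hom(B,R)$ have dimension $1$ and are spanned by $\mathrm{coev}$ and $\mathrm{ev}$. They contain the nonzero maps $j\iota_d$ and $\epsilon_d\pi$. By Lemma \ref{trace} we therefore have, up to a nonzero scalar independent of $f$,
$$c_wf=\epsilon_d\circ(\pi fj)\circ\iota_d\,(1).$$
For $f\in R_k$, the map $\pi fj$ lies in $\Hom(B_d(a),B_d(2k-a))$. By (S1) it vanishes if $k<a$, and it is a scalar if $k=a$. The maps $j$ and $\pi$ induce isomorphisms on $H_d^{-a}$ and on $H_d^a$ respectively. So this scalar is the matrix of $f:H^{-a}\to H^a$ in fixed bases. It is a fixed nonzero multiple of $(e,fe)$, because the pairing between these two lines is perfect.
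\end{proof}

\subsection{Main result}
For $w\in W$ and $k\geq0$ we set
$$\Phi_w^k(\xi,\eta)=\sum_{y\leq w}(-1)^{\ell(y)}P_{y,w}(1)\,b_y(\xi,\eta)^k\qquad(\xi,\eta\in\nR^S).$$
We write $f\doteq g$ if $f$ is a nonzero real multiple of $g$. For finite Weyl groups, part (1) of the next theorem is due to Joseph \cite{Jos}.

\begin{Th}\label{lorentz}
There is a unique family of polynomials $p_w\in\nR[x_s\mid s\in S]$, indexed by $w\in W$ and normalised by $p_w(1,\ldots,1)=1$, with the following properties.
\begin{enumerate}
\item Let $a=\ba(w)$. Then $\Phi_w^k=0$ for $k<a$, and
$$\Phi_w^a(\xi,\eta)\doteq p_{w^{-1}}(\xi)\,p_w(\eta),\qquad c_w(\la^a)\doteq p_w(\la)\,p_{w^{-1}}(\al).$$
The polynomial $p_w$ only depends on the left cell of $w$.
\item The polynomial $p_w$ is Lorentzian, of degree $\ba(w)$.
\end{enumerate}
If $w\in W_I$, then $p_w$ only involves the variables in $I$, and it is the same in $W_I$ and in $W$.
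\end{Th}
\begin{proof}
By Lemma \ref{by}, the value of $c_w(\la^k)$ at $\mu\in\fh$ is
$$\sum_{i=0}^k(-1)^i\binom{k}{i}\sg\la,\mu\sd^{k-i}\,\Phi_w^i(\mu,\la).$$
Proposition \ref{rankone} and induction on $k$ show that $\Phi_w^k=0$ for $k<a$. For $k=a$ we then obtain, with the notation of that proposition,
\begin{equation}\label{product}
(-1)^a\,\Phi_w^a(\mu,\la)=\big(c_w(\la^a)\big)(\mu)=\kappa\,f_d(\mu)\,V_w(\la),\quad\text{where }V_w(\la)=(e,\la^ae).
\end{equation}
We have $f_d\neq0$ by Lemma \ref{fd} and $V_w\neq0$ by (S4). The left-hand side only depends on the coordinates of $\la$ and $\mu$. Hence $f_d$ and $V_w$ are polynomials in the coordinates, and we regard them as polynomials on $\nR^S$.

By Lemma \ref{by} we have $\Phi^a_{w^{-1}}(\xi,\eta)=\Phi^a_w(\eta,\xi)$. Comparing \eqref{product} for $w$ and for $w^{-1}$ gives $V_w\doteq f_{d'}$, where $d'$ is the Duflo involution in the left cell of $w$, and $V_{w^{-1}}\doteq f_d$. By (S4), $V_w$ does not vanish at $(1,\ldots,1)$, and we let $p_w$ be its normalised multiple. This proves (1) and the uniqueness. The last assertion follows from Lemma \ref{by} and (A4).

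\medskip

We prove (2). Multiplying the form on $H$ by a sign, we may assume that $\varepsilon_a=1$. For $\la_1,\ldots,\la_a\in\fh^*$ we have
$$D_{\la_1}\cdots D_{\la_a}V_w=a!\,(e,\la_1\cdots\la_ae).$$
Let the $\la_i$ be dominant regular. Since $H^{a+2}=0$, this number is positive by (S5).

Assume now that $a\geq2$. Up to a positive factor, the quadratic form $D_{\la_1}\cdots D_{\la_{a-2}}V_w$ comes from the bilinear form
$$\beta(\nu,\nu')=(\nu e,\la_1\cdots\la_{a-2}\,\nu'e)\qquad(\nu,\nu'\in\fh^*).$$
We have just seen that $\beta(\la_{a-1},\la_{a-1})>0$. Let $\nu$ be such that $\beta(\la_{a-1},\nu)=0$. The vector $\la_1\cdots\la_{a-1}\nu e$ lies in the line $H^a$ and is orthogonal to $e$, so it is zero. We may therefore apply (S5) to $u=\nu e\in H^{-a+2}$. As $\varepsilon_{a-2}=-1$, we get $\beta(\nu,\nu)\leq0$. Thus $\beta$ has exactly one positive eigenvalue, and Lemma \ref{criterion} shows that $V_w$ is Lorentzian.
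\end{proof}

\begin{Exa}
Let $W_I$ be finite and let $w$ be its longest element. Then $c_w$ is the antisymmetriser of $W_I$, and $p_w(\al)$ is proportional to the product of the positive roots of $W_I$. In type $A_3$, for $w=s_1s_3s_2$, we have $c_w=c_{s_1s_3}(1-s_2)$ and $\ba(w)=2$. Hence
$$p_w\doteq(x_1+x_2)(x_3+x_2)-x_1x_3=x_2(x_1+x_2+x_3).$$
\end{Exa}

\section{On the Newton polytope}\label{newton}

\subsection{Adjoining a generator}
Fix $I\subset S$. Let $(W',S')$ be the Coxeter system with $S'=S\sqcup\{n\}$ which contains $(W,S)$ and satisfies
$$m_{sn}=2\ \text{ for }s\in I\quand m_{sn}=\infty\ \text{ for }s\in S\setminus I.$$
We set $I'=I\cup\{n\}$. For $w\in W$ we have $C_wC_n=C_{wn}$ and $(wn)_{I'}=w_In$. By (A4) we have $\ba(w_In)=\ba(w_I)+1$. In this subsection $\cH$ denotes the Hecke algebra of $W'$.

\begin{Lem}\label{sandwich}
Let $z\in W$. If $z\in W_I$ then $C_nC_zC_n=(q+q^{-1})C_{zn}$. Otherwise $C_nC_zC_n\in\cH_{\leq0}$.
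\end{Lem}
\begin{proof}
The first statement is clear. Let $y\in W\setminus W_I$. We claim that $\ell(nyn)=\ell(y)+2$. If not, the exchange condition gives $ny=yn$, hence $y\al_n=\al_n$. But the coordinates of $-\al_n$ are $0$ on $I$ and $2$ on $S\setminus I$, so its stabiliser in $W$ is $W_I$. This proves the claim, and therefore
$$C_nT_yC_n=T_{nyn}+q^{-1}T_{ny}+q^{-1}T_{yn}+q^{-2}T_y\in\cH_{\leq0}.$$
For $y\in W_I$ we have $C_nT_yC_n=(q+q^{-1})T_yC_n\in q\cH_{\leq0}$. If $z\notin W_I$, such a $y$ is different from $z$, so $P_{y,z}\in q^{-1}\nZ[q^{-1}]$. The result follows by expanding $C_z$.
\end{proof}

\begin{Prop}\label{samelevel}
Let $w\in W$ be such that $\ba(w_I)<\ba(w)$. Then $\ba(wn)=\ba(w)$.
\end{Prop}
\begin{proof}
Let $b=\ba(wn)$ and let $d$ be the Duflo involution in the left cell of $wn$. We have
$$C_{(wn)^{-1}}C_{wn}=\sum_{z\in W}h_{w^{-1},w,z}\,C_nC_zC_n.$$
Let $g_z$ be the coefficient of $C_d$ in $C_nC_zC_n$. By (A3), the coefficient of $C_d$ on the left-hand side has degree $b$. So there is $z\in W$ such that $g_z\neq0$ and
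$$\deg h_{w^{-1},w,z}+\deg g_z\geq b.$$

Assume that $z\in W_I$. By Lemma \ref{sandwich} we have $d=zn$ and $\deg g_z=1$. Then $\deg h_{w^{-1},w,z}\geq b-1=\ba(z)$, and $z\sim_{\cL}w$ by (A2). Now (A5) gives $\ba(w_I)=\ba(z)=\ba(w)$, contrary to the hypothesis.

Hence $z\notin W_I$, and $\deg g_z\leq0$ by Lemma \ref{sandwich}. Since $g_z\neq0$ we have $d\leq_{\cLR}z$, so
$$b\leq\deg h_{w^{-1},w,z}\leq\ba(z)\leq b.$$
By (A2) again $z\sim_{\cL}w$, and therefore $b=\ba(z)=\ba(w)$.
\end{proof}

\begin{Lem}\label{difference}
Let $\omega=\sum_{s\in S\setminus I}e_s$.
\begin{enumerate}
\item If $w\in W$ and $\ba(w_I)<\ba(w)$, then $p_{wn}\doteq p_w(x+2x_n\omega)-p_w(x)$.
\item If $u\in W_I$, then $p_{un}=x_np_u$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $a=\ba(w)$, which equals $\ba(wn)$ by Proposition \ref{samelevel}. We apply Theorem \ref{lorentz} in $W'$. Since $c_{wn}=c_w(1-n)$, we have
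$$c_{wn}(\la^a)\doteq\big(p_w(\la)-p_w(n\la)\big)\,p_{w^{-1}}(\al).$$
It remains to note that $(n\la)_s=\la_s$ for $s\in I$ and $(n\la)_s=\la_s+2\la_n$ for $s\in S\setminus I$.

(2) For $y\in W_I$ we have $b_{yn}=b_y+\xi_n\eta_n$. Let $k=\ba(u)+1$. As $\Phi_u^i=0$ for $i<k-1$, the binomial formula gives $\Phi^k_{un}=-k\,\xi_n\eta_n\,\Phi_u^{k-1}$.
\end{proof}

\subsection{The monomials of $p_w$}
For a nonzero polynomial $f$, let $\ini_If$ be its homogeneous component of lowest degree with respect to the variables indexed by $I$.

\begin{Th}\label{restriction}
Let $w\in W$ and $I\subset S$. Then $\ini_Ip_w=p_{w_I}\cdot g$, where $g$ is a polynomial in the variables indexed by $S\setminus I$. In particular
$$\min\{m(I)\mid m\in\supp p_w\}=\ba(w_I).$$
\end{Th}
\begin{proof}
The polynomial $\ini_Ip_w$ is a limit of positive multiples of rescalings of $p_w$, so it is Lorentzian. By Lemma \ref{split} we can write $\ini_Ip_w=f\cdot g$, where $f$ and $g$ are homogeneous with nonnegative coefficients, $f$ is in the variables of $I$ and $g$ is in those of $S\setminus I$.

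We prove that $f\doteq p_{w_I}$ by induction on $r=\ba(w)-\ba(w_I)$, for all Coxeter systems of finite rank at once.

Let $r=0$. Since $w\leq_{\cL}w_I$, we have $w\sim_{\cL}w_I$ by (A1). Hence $p_w=p_{w_I}$, and this polynomial only involves the variables of $I$.

Let $r>0$. We form $W'$ and $I'$ as above, and we note that $S'\setminus I'=S\setminus I$. Let $k=\deg g$. As $p_w$ is homogeneous, $fg$ is its component of highest degree in the variables of $S\setminus I$. By Lemma \ref{difference}~(1), the polynomial
$$p_w(x+2x_n\omega)-p_w(x)=\sum_{j\geq1}\frac{(2x_n)^j}{j!}\,D_\omega^jp_w$$
is a nonzero multiple of $p_{wn}$. In particular $k\geq1$. Its degree in the variables of $S\setminus I$ is at most $k-1$, and its component of degree $k-1$ is $2x_nf\cdot D_\omega g$. This component is nonzero, because $g$ has nonnegative coefficients. Thus
$$\ini_{I'}p_{wn}\doteq x_nf\cdot D_\omega g.$$
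By Proposition \ref{samelevel} we have $\ba(wn)-\ba((wn)_{I'})=r-1$. The induction hypothesis and Lemma \ref{difference}~(2) give $x_nf\doteq p_{w_In}=x_np_{w_I}$, as required.
\end{proof}

\begin{Th}\label{support}
Let $w\in W$. Then
$$\supp p_w=\{m\in\nN^S\mid m(S)=\ba(w)\text{ and }m(I)\geq\ba(w_I)\text{ for all }I\subset S\}.$$
For all $I,J\subset S$ we have
$$\ba(w_I)+\ba(w_J)\leq\ba(w_{I\cup J})+\ba(w_{I\cap J}).$$
\end{Th}
\begin{proof}
This follows from Theorems \ref{lorentz} and \ref{restriction}, together with (L4).
\end{proof}

\begin{Cor}\label{meets}
The left cell of $w$ meets $W_I$ if and only if $p_w$ only involves the variables in $I$. Hence a two-sided cell meets a finite standard parabolic subgroup if and only if, for one of its elements $w$, the variables occurring in $p_w$ generate a finite group.
\end{Cor}
\begin{proof}
If the left cell meets $W_I$, we apply Theorem \ref{lorentz}. Conversely, if $p_w$ only involves the variables in $I$, then $\ba(w_I)=\ba(w)$ by Theorem \ref{restriction}, and $w\sim_{\cL}w_I$ by (A1).
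\end{proof}

\begin{Rem}
The inequality of Theorem \ref{support} also holds for the unequal parameters called quasisplit in \cite[Chapter 16]{bible}. In that case $W$ is the fixed point group of a diagram automorphism of a Coxeter group with equal parameters. Both the $\ba$-function and the maps $w\mapsto w_I$ are then obtained by restriction from the larger group.
\end{Rem}

\subsection{A min--max formula for the $\ba$-function}\label{minmax}
We recall the polymatroid intersection theorem of Edmonds \cite{Edm}. Let $E$ be a finite set, and let $\rho_1,\rho_2$ be increasing submodular functions from the subsets of $E$ to $\nN$ which vanish at $\emptyset$. Consider the $z\in\nN^E$ such that $z(F)\leq\rho_1(F)$ and $z(F)\leq\rho_2(F)$ for all $F\subset E$. Then the maximum of $z(E)$ equals the minimum of $\rho_1(F)+\rho_2(E\setminus F)$.

\begin{Th}\label{formula}
Let $I,J\subset S$ be disjoint, let $x\in W_I$ and let $y\in W_J$. Then
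$$\ba(xy)=\max_{K,L}\big(\ba(x_K)+\ba((y^{-1})_L)\big),$$
where $(K,L)$ runs over the pairs $K\subset I$, $L\subset J$ such that $m_{st}=2$ for all $s\in K$ and $t\in L$.
\end{Th}
\begin{proof}
Let $k$ be the maximum. For each pair $(K,L)$, the element $x_K((y^{-1})_L)^{-1}$ is the middle factor of a length-additive factorisation of $xy$. So $\ba(xy)\geq k$ by (A1) and (A4).

\medskip

For the opposite inequality, we first reduce to the case $\ba(x)=\ba(y)=k$. The pairs $(I,\emptyset)$ and $(\emptyset,J)$ show that $\ba(x),\ba(y)\leq k$. Adjoin to $I$ a set $N$ of $k-\ba(x)$ new generators which commute with each other and with $I$. Adjoin to $J$ a set $N'$ of $k-\ba(y)$ new generators in the same way. Give the label $\infty$ to all other new pairs. Replace $x$ by $(\prod_{n\in N}n)\,x$ and $y$ by $y\prod_{n\in N'}n$. This does not decrease $\ba(xy)$. It does not change the maximum either, since $L$ must be empty if $K$ meets $N$, and $K$ must be empty if $L$ meets $N'$.

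\medskip

Assume then that $\ba(x)=\ba(y)=k$. Let $E$ be the set of pairs $(s,t)\in I\times J$ with $m_{st}\geq3$. For $F\subset E$, let $F_1\subset I$ and $F_2\subset J$ be its two projections, and set
$$\rho_1(F)=k-\ba(x_{I\setminus F_1})\quand\rho_2(F)=k-\ba((y^{-1})_{J\setminus F_2}).$$
These functions are increasing and vanish at $\emptyset$. They are submodular by Theorem \ref{support}. For any $F$, no element of $E$ joins $K=I\setminus F_1$ to $L=J\setminus(E\setminus F)_2$. Therefore
$$\rho_1(F)+\rho_2(E\setminus F)=2k-\ba(x_K)-\ba((y^{-1})_L)\geq k.$$
By Edmonds' theorem there is $z\in\nN^E$ with $z(E)=k$ which is bounded by $\rho_1$ and $\rho_2$.

List the elements of $E$ with multiplicities $z$ as $(s_1,t_1),\ldots,(s_k,t_k)$, and let $m=\sum e_{s_i}$ and $m'=\sum e_{t_i}$. Let $K\subset I$, and let $F$ be the set of pairs in $E$ whose first entry is not in $K$. Then
$$m(I\setminus K)=z(F)\leq\rho_1(F)\leq k-\ba(x_K).$$
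So $m\in\supp p_x$ by Theorem \ref{support}. In the same way $m'\in\supp p_{y^{-1}}$.

\medskip

Polarising the formula of Theorem \ref{lorentz}, we find that
$$c_x(\nu_1\cdots\nu_k)=\kappa\,(D_{\nu_1}\cdots D_{\nu_k}p_x)\,p_{x^{-1}}(\al)\qquad(\nu_i\in\fh^*)$$
for a constant $\kappa\neq0$. We apply this to each monomial of $p_{y^{-1}}(-\al)$. For $t\in J$, the coordinate of $-\al_t$ at $s\in I$ is $-A_{st}$. It is nonnegative, and it is positive when $(s,t)\in E$. Since $p_x$ and $p_{y^{-1}}$ have nonnegative coefficients, each monomial contributes a nonnegative multiple of $\kappa\,p_{x^{-1}}(\al)$. The monomial with exponent $m'$ contributes a positive multiple, because $m\in\supp p_x$.

Hence $c_x(p_{y^{-1}}(\al))\neq0$. As $p_{y^{-1}}(\al)\in c_yR_k$, the operator $c_{xy}=c_xc_y$ does not vanish on $R_k$. Proposition \ref{rankone} now gives $\ba(xy)\leq k$.
\end{proof}

\begin{Exa}
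In type $A_4$ let $x=s_1s_2s_1$ and $y=s_3s_4s_3$. The maximum is reached for $K=\{s_1,s_2\}$ and $L=\{s_4\}$, so $\ba(xy)=4$. Indeed $xy$ is the permutation $32541$, whose Robinson--Schensted shape has columns of lengths $3$ and $2$. The theorem shows that the value remains $4$ if the label of the edge $\{s_2,s_3\}$ is replaced by any $m\geq3$.
\end{Exa}

\section{Finite and affine Weyl groups}\label{weyl}

The Cartan matrix of a finite or affine root system is conjugate to $A$ by a positive diagonal matrix. We may therefore use the usual normalisation of the roots. This only rescales the variables of $p_w$, and affects neither its support nor the Lorentzian property.

\subsection{Goldie ranks}
Let $\mathfrak{g}$ be a complex semisimple Lie algebra with Weyl group $W$. For $w\in W$ and a dominant regular integral weight $\la$, let $L_w(\la)$ be the simple module of highest weight $-w\la-\rho$. Let $\mathrm{rk}_w(\la)$ be the Goldie rank of $U(\mathfrak{g})/\mathrm{Ann}\,L_w(\la)$.

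By the Kazhdan--Lusztig character formula, the coefficients of $L_w(\la)$ in the basis of Verma modules are the numbers $(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)$. Joseph's theorem \cite[Theorem 5.1]{Jos} then states that $\mathrm{rk}_w$ is a polynomial, proportional to the first nonzero term of the sequence
$$\la\longmapsto\sum_y(-1)^{\ell(y)}P_{y,w}(1)\sg y\la,\rho^\vee\sd^k\qquad(k=0,1,\ldots).$$
By Theorem \ref{lorentz} this term is proportional to $p_w$. Theorems \ref{lorentz} and \ref{support}, together with (L3), give the following.

\begin{Cor}
The Goldie rank polynomial $\mathrm{rk}_w$ is Lorentzian in the variables $\sg\la,\al_s^\vee\sd$, and its monomials are those described in Theorem \ref{support}. If $a=\ba(w)\geq1$, then for all dominant regular integral $\la$ and $\la'$ we have
$$\mathrm{rk}_w(\la+\la')^{1/a}\geq\mathrm{rk}_w(\la)^{1/a}+\mathrm{rk}_w(\la')^{1/a}.$$
\end{Cor}

\subsection{The lowest two-sided ideal}
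Let $W$ be an irreducible affine Weyl group. Let $W_0$ be the finite Weyl group, $w_0$ its longest element and $\Delta\in R$ the product of its positive roots. Let $X_0$ be the set of minimal length representatives of $W/W_0$. For $z\in X_0$ we have $\ba(zw_0)=\ell(w_0)$, since the $\ba$-function is bounded by $\ell(w_0)$ \cite{Lus1}. Moreover
$$C_{zw_0}=\mathbf{P}(z)C_{w_0},\quad\text{where }\mathbf{P}(z)=\sum_{u\in X_0}P_{uw_0,zw_0}T_u.$$
For $z$ in the fundamental box, $\mathbf{P}(z)$ is the element which appears in the cellular basis of \cite{Gui}. Letting both sides act on $R_{\ell(w_0)}$, we get
\begin{equation}\label{lowest}
p_{w_0z^{-1}}(\al)\doteq\sum_{u\in X_0}(-1)^{\ell(u)}P_{uw_0,zw_0}(1)\;u\Delta.
\end{equation}

Now let $G$ be a simply connected simple algebraic group in characteristic $l$. We take $l$ large enough for Lusztig's character formula to hold for restricted weights \cite{AJS}. Let $W$ be its affine Weyl group, generated by the reflections in the hyperplanes $\sg\nu,\al^\vee\sd\in l\nZ$. An integral weight $\nu$ in the interior of the fundamental alcove has positive coordinates
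$$x_i=\sg\nu,\al_i^\vee\sd\quand x_0=l-\sg\nu,\al_0^\vee\sd,$$
where $\al_0^\vee$ is the highest coroot. These affine functions are the simple roots of $W$.

\begin{Cor}
Let $z\in X_0$ be such that the weight $z^{-1}\nu-\rho$ is restricted. Then the dimension of the simple module $L(z^{-1}\nu-\rho)$ is a Lorentzian polynomial in $x_0,x_1,\ldots$, whose monomials are given by Theorem \ref{support} with $w=w_0z^{-1}$. In particular it is a log-concave function of $(\nu,l)$.
\end{Cor}
\begin{proof}
Lusztig's formula expresses the character of this module as the sum over $u\in X_0$ of the Weyl characters of highest weight $u^{-1}\nu-\rho$, with coefficients $(-1)^{\ell(z)-\ell(u)}P_{uw_0,zw_0}(1)$. By Weyl's formula, the dimension of this Weyl character is a fixed multiple of $(u\Delta)(\nu)$. The result follows from \eqref{lowest}.
\end{proof}

\begin{Exa}
Let $G=SL_3$. For $z=1$ the dimension is $\frac12x_1x_2(x_1+x_2)$. For $z=s_0$ it is $\frac12f$, where
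\begin{align*}
f&=(x_0+x_1)(x_0+x_2)(2x_0+x_1+x_2)-x_1x_2(x_1+x_2)\\
&=x_0\,(2x_0^2+3x_0x_1+3x_0x_2+x_1^2+4x_1x_2+x_2^2).
\end{align*}
Here $w=w_0s_0$. For a proper subset $I$ of $S$ we have $\ba(w_I)=1$ if $s_0\in I$, and $\ba(w_I)=0$ otherwise. Accordingly, the monomials of $f$ are exactly the cubic monomials divisible by $x_0$.

The derivatives of $f$ with respect to $x_1$ and $x_2$ are products of two linear forms. The derivative with respect to $x_0$ has Hessian
$$\begin{pmatrix}12&6&6\\6&2&4\\6&4&2\end{pmatrix},$$
with eigenvalues $18$, $0$ and $-2$. So the inequalities of Theorem \ref{lorentz} are already sharp in the lowest two-sided cell of type $\tilde{A}_2$.
\end{Exa}

\end{document}
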